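# Regulating pseudo-Anosov flows from actions on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari and Fenley proved that an ℝ-covered foliation of a closed atoroidal 3-manifold has a regulating pseudo-Anosov flow. We remove both the foliation and the manifold from the hypotheses. It suffices to have a finitely generated, torsion-free, residually finite group without ℤ², acting on ℝ so that one coarse level set is coarsely equivalent to ℍ². For closed hyperbolic 3-manifolds we then characterize the leaf-space actions of ℝ-covered foliations by two finiteness conditions. This answers Calegari's realization question for these manifolds.

## 1. Introduction

Actions on ℝ preserve orientation and have no global fixed point. They need not be faithful or minimal. An action of G is *realized* on a closed 3-manifold M if G = π₁M and M has a foliation whose lift to the universal cover has planar leaves and leaf space equivariantly homeomorphic to ℝ. Such a foliation is taut, co-oriented and ℝ-covered. A transverse flow is *regulating* if every lifted orbit meets every lifted leaf. Pseudo-Anosov flows are topological. Foliations are C⁰, and their leaves may be smoothed by [C3].

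### Previous results

Calegari [C1] and Fenley [F1] proved that a co-oriented ℝ-covered foliation of a closed orientable aspherical atoroidal 3-manifold has a regulating pseudo-Anosov flow. The flow is unique [F2] and quasigeodesic [F3]. There are versions for one-sided branching [C2] and for atoroidal pieces [F4]. All these results start with a foliation.

Following Gabai, Calegari [C1, §5.3] asked for a list of properties, even a conjectural one, that a realization theorem for actions on ℝ should require. The closest results I know are these.

- Stallings' fibration theorem and its extension by Bieri–Neumann–Strebel [BNS] settle the case of actions by translations.
- Meigniez [Me] realizes every taut, compactly generated one-dimensional pseudogroup on some 3-manifold. The manifold and its group are not prescribed.
- Calegari–Loukidou [CL1, CL2] obtain pseudo-Anosov flows on a closed hyperbolic 3-manifold from uniform quasimorphisms and uniform actions. The latter hypothesis presupposes a suitable supply of elements moving every point upwards.
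- Heim–Thomas [HT] prove a coarse Stallings theorem for PD³ groups with an unbounded quasimorphism whose quasikernel is coarsely connected.

### New results

Let G be finitely generated, with a left-invariant word metric, and let G act on ℝ. Choose a compact interval I whose interior meets every orbit. The *coarse leaf* at t is

Λ(t) = {g ∈ G : t ∈ gI}.

Any such interval is covered by finitely many translates of the interior of any other. So changing I, or replacing it by its interior, changes Λ(t) by a Hausdorff distance bounded independently of t.

If the action is realized, Λ(t) is coarsely equivalent to the lifted leaf at t. This follows from cocompactness and the uniform properness of leaves [C1, §2.2]. In the setting of Calegari and Fenley, Λ(0) is therefore coarsely equivalent to ℍ², by Candel's uniformization theorem. We show that this single consequence suffices.

**Theorem A.** *Let G be a finitely generated, torsion-free, residually finite group acting on ℝ. Suppose Λ(0) is coarsely equivalent to ℍ².*

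1. *The action of some finite-index subgroup is realized on a closed orientable aspherical 3-manifold.*
2. *If G contains no ℤ², the action of G itself is realized, by a foliation with a regulating pseudo-Anosov flow. More precisely, G acts on a plane O so that (O×ℝ)/G is a closed 3-manifold. The leaves are the images of the planes O×{t}, and the flow lines are the images of the vertical lines.*

No hyperbolicity, Poincaré duality or finite presentability of G is assumed. Nor do we assume a quasimorphism or an element acting without fixed points.

For 3-manifold groups the reference to ℍ² can be removed. Let M = ℍ³/G be closed and orientable, and let G act on ℝ. Choose a continuous equivariant map f: ℍ³ → ℝ, that is, a section of the associated flat ℝ-bundle. Let Z = f⁻¹(0), and let Z_r be its closed r-neighbourhood. Let U_r^± be the part of ℍ³∖Z_r on which ±f > 0.

**Theorem B.** *The action is realized on M if and only if for every r there is R ≥ r such that*

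- **(E)** *U_R^+ lies in one component of U_r^+, and U_R^− lies in one component of U_r^−;*
- **(H)** *the map H₁(Z_r; ℤ/2) → H₁(Z_R; ℤ/2) is zero.*

*In that case the foliation and the orbits of its regulating pseudo-Anosov flow are determined by the action, up to a homeomorphism homotopic to the identity.*

Applied to the dynamical realization of a left order, Theorem B produces a taut foliation from conditions on the coarse shape of the positive cone.

**Corollary C.** *If the action commutes with t ↦ t+1, then (E) implies (H). Such an action is thus the holonomy of a slithering of M over the circle if and only if it satisfies (E).*

The Calegari–Fenley theorem is an input, used once a foliation of a finite cover has been built. The main new step is the construction of planes in §2. I do not know whether residual finiteness can be dropped, or whether (E) implies (H) in general.

## 2. Replacing coarse leaves by planes

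Assume the hypotheses of Theorem A. Let X = {t⁻, t⁺ : t ∈ ℝ}, ordered lexicographically with t⁻ < t⁺, and give it the order topology. This space is first countable. Its compact open sets are the finite unions of intervals [a⁺, b⁻]. Take I = [a,b] with a, b ∈ G·0, and put

Λ_x = {g : x ∈ g[a⁺, b⁻]}.

Then Λ_{hx} = hΛ_x, and the condition g ∈ Λ_x is compact and open in x. The sets Λ_{t^±} are uniformly close to Λ(t).

**Proposition 1.** *There are a finite-index normal subgroup Γ of G, a locally finite 2-complex 𝒦 with a free cocompact Γ-action, and a Γ-equivariant family of subcomplexes Π_x ≅ ℝ², x ∈ X, such that {x : σ ⊂ Π_x} is compact and open for every cell σ.*

A coarse equivalence of ℍ² does not determine a homeomorphism. It does determine a mapping class once the plane is punctured along a sparse net. We extract a canonical cell decomposition from this structure. The use of punctures is reminiscent of Casson and Jungreis' proof of the convergence group theorem. The uncrossing argument is in the spirit of Dunwoody's minimal cuts and Toussaint's relative neighbourhood graph.

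### 2.1 Charts

A *chart* at x is a map q: Λ_x → ℍ² with C-dense image such that

α(d(g,h)) ≤ d(qg,qh) ≤ β(d(g,h)).

Here α ≤ β are nondecreasing functions tending to infinity.

Suppose x_n → x, and q_n are charts at x_n with common α, β, C. The sets Λ_{x_n} eventually agree with Λ_x on each ball. After composing with isometries and passing to a subsequence, the q_n converge pointwise to a chart at x with the same constants. For any bounded B ⊂ ℍ², the sets q_n⁻¹(B) then lie in one finite set.

We claim that charts exist at all x with common constants. Over G·0 this follows by translation. Over a point t in the closure of G·0, the limit argument gives a chart at one of t^±, and hence at the other. If t lies in a complementary interval (c,d) of that closure, then Λ_{t^±} = Λ_{c⁺}, because a, b ∈ G·0. This proves the claim. Fix such α, β, C.

A coarse self-equivalence of ℍ² is a quasi-isometry. By the Beurling–Ahlfors extension, it is at bounded distance from a bi-Lipschitz homeomorphism, with uniform constants. Hence there are K ≥ 1 and c such that any two charts q, q′ at the same x satisfy

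d(Fqg, q′g) ≤ c for all g ∈ Λ_x,  (1)

for some K-bi-Lipschitz homeomorphism F of ℍ².

### 2.2 Punctures and chains

Choose s, r, ρ, r′, D, in this order, so that

- α(s) > 2C+1;
- α(r) > Kβ(s)+2c+1;
- ρ > β(r)+2C+2;
- α(r′) > ρ+C;
- α(D) > 10(Kβ(r′)+c+1).

By residual finiteness, there is a finite-index normal subgroup Γ with no nontrivial element of length at most D. Distinct points in one coset of Γ are then more than D apart.

Go through the cosets in a fixed order. In each, select all points of Λ_x that are more than D from the points already selected. The result is a maximal D-separated set V_x ⊂ Λ_x. It depends Γ-equivariantly on x, and the condition g ∈ V_x is locally constant in x.

A *chain of length n* at x is a sequence (v, g₁, …, g_n, w), with n ≥ 1, v, w ∈ V_x and g_i ∈ Λ_x, such that

d(g_i, V_x) ≥ r,  d(g_i, g_{i+1}) ≤ s,  d(v,g₁) ≤ r′,  d(g_n,w) ≤ r′.

A given sequence is a chain on a compact open subset of X.

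For a chart q, put S_q = ℍ²∖q(V_x). The *q-image* of a chain is the piecewise geodesic through the images of its terms. It runs from puncture to puncture, with interior in S_q. Homotopies of such paths fix the endpoints and keep the interiors in S_q.

**Lemma 2.**

(a) *A path between punctures made of at most m geodesic segments, each of length at most m, is homotopic to the image of a chain of length at most n(m). The bound is independent of x and q.*

(b) *For charts q, q′ at x, some homeomorphism of ℍ² sends q(v) to q′(v) for all v ∈ V_x, and sends the q-image of every chain to a path homotopic to its q′-image.*

*Proof.* (a) The ρ-discs about the punctures are disjoint. Push the path radially out of them, keeping only an initial and a final radial segment inside. The length remains bounded in terms of m. Sample the middle part at intervals of length at most 1, and replace each sample by a point of q(Λ_x) within C. The choice of constants makes the resulting sequence a chain. The geodesic homotopy of the middle part stays within C+1 < ρ of the samples, so it avoids the punctures.

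For the two ends, use the following fact: in a disc containing just one puncture, all paths from that puncture to a given point are homotopic.

(b) Take F as in (1). Compose it with a homeomorphism, supported in the disjoint (c+1)-discs about the points q′(v), that sends Fq(v) to q′(v).

The F-image of [qg_i, qg_{i+1}] and the segment [q′g_i, q′g_{i+1}] both lie in the ball of radius Kβ(s)+c about q′g_i. This ball misses all the (c+1)-discs, so the geodesic homotopy works on the middle part. The two initial segments lie in the disc of radius Kβ(r′)+c+1 about q′(v), which contains no other puncture. The fact above applies to them, and likewise to the final segments. ∎

The set q(V_x) is separated and uniformly dense. Its Delaunay decomposition can therefore be subdivided into a geodesic triangulation of ℍ², with the same vertices and uniformly bounded edges. Identify each triangle, minus its vertices, with an ideal hyperbolic triangle, gluing without shear. This gives S_q a complete hyperbolic structure whose universal cover carries the Farey tessellation.

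We call the Farey vertices *cusps* and the geodesics between distinct cusps *chords*. Two chords *cross* if their four endpoints are distinct and linked. An *arc* is an orbit of chords under the deck group, or equivalently an essential homotopy class of paths between punctures.

The *size* of an arc, or of any of its chords, is the least length of a chain representing it. By Lemma 2(b), the arcs, their sizes, and the crossing pattern of their chords do not depend on the chart. By Lemma 2(a), there is n₀ such that every Farey edge, in every chart, has size at most n₀. Also,

a chord crossing at most k Farey edges has size bounded in terms of k.  (2)

A chord crosses only finitely many chords of size at most n. Indeed, only finitely many chains of that length have images meeting a given representative path, and two arcs have finite intersection number.

A *configuration* is a finite set of chords that is connected under the relation "cross or share a cusp".

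**Lemma 3 (locality).** *Fix finitely many chains at x. For all y near x they are chains at y. Moreover the same ones are essential, the same pairs are homotopic, and their lifts form the same configurations. Here configurations are taken modulo the deck group, with the circular order of their cusps up to reversal.*

*Proof.* Suppose the conclusion fails along y_n → x. Choose charts q_n at y_n converging to a chart q at x. Take a round disc B containing the q-images of the chains in its interior, with no puncture on ∂B.

For large n, the elements of V_{y_n} sent into B by q_n are exactly the elements of V_x sent into B by q. A small homeomorphism of B then matches the two sets of punctures. It also matches the two images of each chain, up to homotopy.

In either punctured plane, the punctured disc is π₁-injective. So each component of its preimage is its universal cover, with the cusps in their own circular order. Lifts of our chains that cross or share a cusp lie in the same component. All the listed data can therefore be read inside the punctured disc, and they agree at x and y_n. This is a contradiction. ∎

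### 2.3 A canonical plane graph

Let E₀ be the set of chords of size at most n₀. For any chord e, let ℓ₀(e) be the number of chords of E₀ crossing e.

By Lemma 3, the value of ℓ₀ on a given chain is locally constant in x. Only finitely many Γ-orbits of sequences occur as chains of bounded length, and each sequence is a chain on a compact set. Hence ℓ₀ ≤ k on E₀ for some k independent of x. Put

E₁ = {e : ℓ₀(e) ≤ k} ⊃ E₀.

By (2), the chords of E₁ have size at most some n₁. Let ℓ₁(e) be the number of chords of E₁ crossing e. As before, ℓ₁ is locally constant on chains and uniformly bounded on E₁.

Put ℓ = (ℓ₀, ℓ₁), with values in ℤ² ordered lexicographically. Define

E = {ab ∈ E₁ : no cusp c ≠ a,b has both ℓ(ac) < ℓ(ab) and ℓ(cb) < ℓ(ab)}.

**Lemma 4.** *No two chords of E cross. The endpoints of each chord of E₁ are joined by a path of chords of E of uniformly bounded length.*

*Proof.* A chord of E₁∖E can be replaced by two chords with smaller ℓ, and these lie in E₁. Since ℓ takes boundedly many values on E₁, the second statement follows.

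Suppose ab, cd ∈ E cross, with A = ℓ(ab) ≥ B = ℓ(cd). Consider the quadrilateral having these chords as diagonals. A chord crossing one side crosses at least one diagonal. A chord crossing two opposite sides crosses both diagonals. So for i = 0, 1, the sum of ℓ_i over two opposite sides is at most its sum over the diagonals. For i = 1 the inequality is strict, because ab ∈ E₁ crosses cd and crosses no side. Thus

ℓ(ac)+ℓ(bd) < A+B and ℓ(ad)+ℓ(bc) < A+B.

Since ab ∈ E, we may assume ℓ(ac) ≥ A, after exchanging a and b if necessary. Then ℓ(bd) < B ≤ A. Testing ab against d gives ℓ(ad) ≥ A. Testing cd against b gives ℓ(bc) ≥ B. This contradicts the second inequality. ∎

*Proof of Proposition 1.* The set E is invariant under the deck group. By Lemma 4 it projects to an embedded graph T_x ⊂ ℍ² with vertex set q(V_x). This graph is locally finite because its edges have bounded size. Each edge crosses at most k Delaunay edges, so has uniformly bounded diameter. By Lemma 4, every Delaunay edge can be replaced by a bounded path in T_x. In particular T_x is connected.

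Given p ∈ ℍ², approximate a circle of large fixed radius about p by a loop of Delaunay edges, and then by a loop in T_x. The last loop still winds once around p. So the faces of T_x have uniformly bounded diameter. They are open discs whose boundary walks have uniformly bounded length, and T_x is the 1-skeleton of a cell decomposition Π_x of the plane.

The lifts of the faces are exactly the finite ideal polygons with sides in E and no diagonal in E. So Π_x does not depend on the chart. Whether a chain represents an edge, and whether a closed walk bounds a face, are questions about configurations of finitely many nearby chains. By Lemma 3 the answers are locally constant in x.

Label a vertex by its element of G. Label an oriented edge by the set of chains of length at most n₁ representing it. Label a face by its boundary walk, up to rotation and reversal. Let 𝒦 be the union of the Π_x, with equally labelled cells identified. Each label has bounded complexity and involves a subset of G of bounded diameter. So 𝒦 is locally finite, and Γ acts on it properly and cocompactly. The action is free because Γ is torsion-free.

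Finally, {x : σ ⊂ Π_x} is open and closed. It lies in the compact set {x : v ∈ Λ_x}, where v is any vertex of σ. ∎

## 3. Assembling the manifold

We now prove Theorem A(1). By Proposition 1, the pairs (σ,t) for which σ lies in exactly one of Π_{t⁻}, Π_{t⁺} form finitely many Γ-orbits. In particular these two planes differ in finitely many orbits of cells under H = Stab_Γ(t).

**Lemma 5.** *There is an H-equivariant homeomorphism j_t: Π_{t⁻} → Π_{t⁺} that is the identity outside finitely many H-orbits of cells.*

*Proof.* Both planes are contractible free H-complexes. So the identity of their common subcomplex Δ extends to equivariant maps in both directions, which are equivariant homotopy inverses rel Δ.

Pass to the quotient surfaces S₋ and S₊. Only finitely many cells lie outside Δ/H. Choose compact connected subsurfaces C_± ⊂ S_± with the same complement, which lies in Δ/H and may be empty. Take them large enough that their interiors contain these cells, their images, and their tracks under the homotopies.

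The map C₋ → C₊ is then a homotopy equivalence that is the identity on the boundary. By Nielsen's theorem [He, Theorem 13.1], or trivially for discs, it is homotopic rel boundary to a homeomorphism. Extend by the identity and lift the homotopy. ∎

Choose the maps j_t equivariantly in t, taking the identity when the two planes are equal. Call t *bad* for a cell σ of Π_{t⁻} ∪ Π_{t⁺} unless σ lies in both planes and j_t fixes it pointwise. The bad pairs form finitely many Γ-orbits. So each cell has finitely many bad values.

Let Ñ be the disjoint union of the planes Π_{t⁻}, t ∈ ℝ. Let W be a relatively compact open subset of Π_{t⁻}. Choose ε so that the cells meeting the closure of W or of j_t(W) have no bad value in (t−ε, t+ε), except possibly t. Define a *box* W×(t−ε, t+ε) → Ñ by

(u,t′) ↦ u ∈ Π_{t′⁻} for t′ ≤ t,  (u,t′) ↦ j_t(u) ∈ Π_{t′⁻} for t′ > t.

Each slice is open in its plane, by invariance of domain. Near any level t′, a box agrees with a box centred at t′, up to a fixed homeomorphism of W. Boxes centred at the same level agree on their common domain. So the boxes form an atlas for a 3-manifold foliated by the planes. It is Hausdorff, since the projection to ℝ is continuous and any two points of one plane lie in one box.

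The group Γ acts on Ñ by homeomorphisms. The evident equivariant map Ñ → 𝒦 takes compact sets to bounded sets, so the action is properly discontinuous and free. For a fixed cell σ, the union of its copies in the planes Π_{t⁻} lies over a bounded interval. It is covered by compact parts of finitely many boxes. Since there are finitely many orbits of cells, the action is cocompact.

Every compact subset of Ñ lies in a finite stack of cylinders D_i×[t_i, t_{i+1}], each contained in a box, where the D_i are closed discs. At each level t_i, add a disc in that plane containing the ends of both adjacent cylinders. The union is contractible. Hence Ñ is contractible.

Thus N = Ñ/Γ is a closed aspherical 3-manifold realizing the action of Γ. After shrinking Γ, we may assume that N is orientable and that Γ is still normal in G. This proves Theorem A(1). ∎

## 4. The flow, and descent to G

Let N be closed, orientable, aspherical and atoroidal, with a co-oriented ℝ-covered foliation. Write λ_t for the lifted leaves, which we may take to be hyperbolic planes. We use the following known facts.

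1. There is a regulating pseudo-Anosov flow φ [C1, F1]. Its orbit space O is a plane, and Ñ ≅ O×ℝ equivariantly.
2. The circles ∂λ_t are equivariantly identified with one universal circle 𝒰. For any t and t′, a dense set of identified pairs in ∂λ_t×∂λ_{t′} are endpoints of geodesic rays at finite Hausdorff distance in Ñ [F2, §3].
3. The circle 𝒰 is the ideal boundary of O, and each projection λ_t → O extends to a homeomorphism of closed discs inducing this identification [F2, §4; F3].
4. The action on the ideal boundary determines the action on O up to conjugacy [BBM]; see also [F2, §§5–6].
5. Points with nontrivial stabilizer are dense in O, since φ is transitive [BBM]. A nontrivial element fixes at most one point of O. Otherwise two closed orbits would be freely homotopic to each other's inverses, which is impossible for a regulating flow; compare [F2, Lemma 4.1].

Regulation and cocompactness also give the following:

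for each r there is T such that φ_{[−T,T]}(y) meets every leaf meeting B(y,r).  (3)

**Lemma 6.** *Suppose N₁ and N₂ are as above and realize the same action of Γ on ℝ. Then there is a unique Γ-equivariant homeomorphism O₁ → O₂.*

*Proof.* First work in one manifold. Suppose geodesic rays in λ_t and λ_{t′} are at finite Hausdorff distance. By (3) and uniform properness, the flow projection of the first ray stays at bounded distance from the second within λ_{t′}. By fact 3, their endpoints are identified in 𝒰. With fact 2, this shows that the graph of the identification ∂λ_t → ∂λ_{t′} is the closure of the set of all such pairs of endpoints.

The orbit maps give a coarsely equivariant quasi-isometry Ñ₁ → Ñ₂. It coarsely matches the leaves at level t, since both correspond to the coarse leaf of Γ at t. It therefore induces equivariant homeomorphisms between their ideal circles. These preserve the relation just described, so they give a conjugacy 𝒰₁ → 𝒰₂. Existence now follows from fact 4, and uniqueness from fact 5. ∎

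*Proof of Theorem A(2).* Take N = Ñ/Γ from §3. It is atoroidal because G contains no ℤ². Let f: Ñ → ℝ be the projection to the leaf space.

Fix h ∈ G. Let γ ∈ Γ act on Ñ as hγh⁻¹, and use h⁻¹∘f as the leaf coordinate. This is a second realization of the given action of Γ. By Lemma 6 there is a unique homeomorphism θ_h of O with

θ_h γ = (hγh⁻¹) θ_h for all γ ∈ Γ.

By uniqueness, h ↦ θ_h is an action of G extending that of Γ.

The diagonal action of G on O×ℝ is properly discontinuous and cocompact, because its restriction to Γ is. It is free because G is torsion-free. The horizontal planes realize the action of G. The oriented vertical lines define a flow on the quotient, whose lift to N is a reparametrization of φ. This flow is therefore expansive, hence pseudo-Anosov by the theorem of Inaba–Matsumoto and Paternain. It is regulating by construction. ∎

## 5. Proof of Theorem B

Choose o ∈ Z, so that f(go) = g(0). Orbits in ℝ are unbounded in both directions. Together with cocompactness, this gives:

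**(∗)** For each r there is κ(r) such that, within κ(r) of any point y, there are y⁺, y⁻ ∈ Go with f > f(y) on B(y⁺,r) and f < f(y) on B(y⁻,r).

The same holds with f(y) replaced by f′(y), for any other continuous equivariant f′. So (E) and (H) do not depend on f. Cocompactness also shows that Z is at finite Hausdorff distance from Λ := Λ(0)·o.

**Necessity.** Take f to be the projection to the leaf space. By (3), for each r there are T and R with Z_r ⊂ φ_{[−T,T]}(Z) ⊂ Z_R. The middle set is contractible and has one complementary component on each side. This gives (E) and (H).

**Uniqueness.** For two realizations, Lemma 6 gives an equivariant homeomorphism O₁×ℝ → O₂×ℝ respecting both factors.

**Sufficiency.** Assume (E) and (H). We shall show that Λ is coarsely equivalent to ℍ². The group G is torsion-free, residually finite and contains no ℤ². So Theorem A will realize the action on a closed aspherical 3-manifold with fundamental group G. By geometrization and Mostow rigidity, that manifold is M.

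The passage from duality and non-amenability to hyperbolicity in Step 5 follows an idea of Kielak–Kropholler [KK]. Compare also [HT].

### Step 1. Condition (E) is uniform

*For each r there is R ≥ r such that any two points of U_R^± at distance at most n are joined in U_r^± by a path whose diameter is bounded in terms of r and n.*

We treat the plus sign. Let R₀ be given by (E), and put κ = κ(0). For y, y′ ∈ Go, let t be the least value of f at an orbit point within R₀+κ of y or y′. By (∗), f > t on the R₀-balls about y and y′.

Since t ∈ G·0, a translate of (E) joins y to y′ by a path on whose closed r-neighbourhood f > t. Choose these paths equivariantly. There are finitely many orbits of pairs at distance at most n, so their paths have bounded diameter. If y, y′ ∈ U_{R₀+κ}^+, then t > 0 and the path lies in U_r^+. Moving arbitrary points to nearby orbit points proves the claim with R = R₀+2κ.

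### Step 2. A graph model

Fix an invariant triangulation of ℍ³ with simplices of diameter at most 1 and with o as a vertex. From now on, "chain" means a locally finite simplicial chain mod 2. Paths are taken in general position.

Let Σ be the boundary of the sum of those 3-simplices on which f > 0 everywhere. It is a 2-cycle in Z₁. Every path from U₁^− to U₁^+ crosses it an odd number of times.

Fix r ≥ 1, and take R as in Step 1. By (∗), each p ∈ Λ has points p^± ∈ U_R^± at bounded distance. Put τ_p = [p⁻,p⁺]. For p, p′ ∈ Λ, Step 1 completes τ_p and τ_{p′} to a loop □(p,p′), using one path in U_r^+ and one in U_r^−. Its diameter is bounded in terms of r and d(p,p′).

Take r = 1. This loop meets Σ only on τ_p and τ_{p′}, an odd number of times on each. Span it by a singular disc inside a ball of comparable size. The preimage of Σ in the disc is a graph with even valence at interior vertices. So it contains a path from τ_p to τ_{p′}.

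The cycle Σ stays a bounded distance from Λ. It follows that there is a constant s with this property: the graph Y with vertex set Λ, joining points at distance at most s, is connected, and d_Y(p,p′) is bounded in terms of d(p,p′). Thus Y has bounded valence and is coarsely equivalent to Λ.

Represent the edges of Y by bounded simplicial paths, all lying in some Z_{r₀} with r₀ ≥ 1. By (H), fix r₁ ≥ r₀ such that every finite 1-cycle in Z_{r₀} bounds a finite chain in Z_{r₁}.

In the other direction, send vertices of the triangulation to nearest vertices of Y, and edges to geodesics of Y. Call this *projection to Y*. On each Z_r, it takes boundaries of triangles to closed paths of bounded length.

### Step 3. The amenable case

Suppose Y has Følner sets F_n, regarded as subsets of Λ(0). Following Plante, use a nonprincipal ultrafilter to define

μ(A) = lim |{g ∈ F_n : g⁻¹(0) ∈ A}| / |F_n| for A ⊂ I.

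If A and hA lie in I, then g ↦ gh⁻¹ is a bijection between the corresponding subsets of Λ(0). It moves points a bounded distance in Y, so μ(A) = μ(hA).

Every bounded subset of ℝ can be cut into finitely many pieces that translate into I. So μ extends to an invariant finitely additive measure on bounded sets. Integrating compactly supported continuous functions gives a nonzero invariant Radon measure ν.

The signed measure χ(g) = ν[0, g(0)) is a homomorphism G → ℝ. Both half-lines have infinite measure. So χ ≠ 0, and Λ(0) is at finite Hausdorff distance from {|χ| ≤ n} for large n. Likewise {±χ ≥ 0}·o is at finite Hausdorff distance from every U_r^±. By (E), both sets {±χ ≥ 0} are coarsely connected.

This says that ±χ lie in the Bieri–Neumann–Strebel invariant. By [BNS, Theorem E], χ is represented by a nonsingular closed 1-form on M. Its kernel foliation realizes the action by the translations χ. Hence {|χ| ≤ n}, and therefore Λ, is coarsely equivalent to ℍ².

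From now on we assume that Y is non-amenable.

### Step 4. An index

Fix r ≥ 1, with R and τ_p as in Step 2. For a 2-chain c in Z_r, and p ∈ Λ with d(p,∂c) > a, let

w_c(p) = c·τ_p ∈ ℤ/2.

Here a is a large constant depending on r. The value w_c(p) depends only on c in B(p,a), and w_Σ = 1.

A loop in a ball that misses ∂c has zero intersection with c. Applying this to □(p,p′) shows that *w_c agrees on adjacent vertices of Y where it is defined*. Since Y is connected and infinite, w_c = 0 whenever c is a finite cycle. Put Ω_c = {p : w_c(p) = 1}.

**Lemma 7.** *There is b, depending only on r, such that ∂c = ∂c′ for some chain c′ supported within distance b of ∂c ∪ Ω_c.*

*Proof.* Call a 3-simplex *far* if its distance from ∂c ∪ Ω_c exceeds b−2, where b is large. Define a 3-chain ψ as follows. If a far simplex has barycentre y ∈ Z_{R+2}, give it the coefficient c·[y,p⁺], where p is a point of Λ nearest to y. Give all other simplices coefficient zero.

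Consider adjacent far simplices with barycentres y and y′. We show that their common face has coefficient zero in c+∂ψ.

- Suppose both barycentres lie in Z_{R+2}. Consider the bounded loop formed by the dual edge yy′, the two segments used to define ψ, and a path in U_r^+ from Step 1. It has zero intersection with c, which is the claim.
- Suppose neither does. Then the face occurs in neither c nor ∂ψ.
- Suppose only y does. Then the face does not occur in c, and y ∈ U_R^±. Join y to p^± by a bounded path in U_r^±. This shows that the coefficient of ψ at y is 0 for the plus sign, and is w_c(p) = 0 for the minus sign.

So c′ = c+∂ψ has the required support. ∎

### Step 5. The graph Y is hyperbolic

Let γ be a mod 2 cycle in Y with n edges. Fill it by a finite chain c in Z_{r₁}. The set Ω_c is finite. By Step 4, its boundary in Y lies within bounded distance of γ. Non-amenability gives |Ω_c| = O(n).

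By Lemma 7, γ bounds a chain of O(n) triangles in a fixed neighbourhood of Z. Projecting to Y, we find a constant m such that *every cycle with n edges is a sum of O(n) closed paths of length at most m*.

Now let a path of length L join the ends of a geodesic of Y and avoid B(z,t), where z is a vertex of that geodesic. The path and the geodesic form a cycle γ with at most 2L edges. Write γ as a sum of short closed paths γ_i as above.

For an integer j < t−1, restrict this equation to the edges with both ends in B(z,j), and take boundaries. The restriction of γ has as boundary two points at distance 2j. Each γ_i contributes an even set of vertices of diameter at most m. That set is empty unless γ_i meets the sphere of radius j. A sequence of overlapping such sets must join the two points. So at least 2j/m of the γ_i meet that sphere.

Each γ_i meets at most m of the spheres. Summing over j shows that L is bounded below by a positive multiple of t², for large t. Bonk [Bo] proved that a geodesic space is Gromov hyperbolic if the least length of such detours grows superlinearly in t. So Y is hyperbolic.

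### Step 6. The graph Y is one-ended and visual

Suppose deleting a finite set splits Y into infinite parts Y₁ and Y₂ with no edges between them. Let Σ₁ be the sum of the triangles of Σ whose nearest vertex of Y lies in Y₁. Then ∂Σ₁ is finite. Adding a finite filling of it gives a cycle c in Z_{r₁}. Far out in Y₁ we have w_c = 1, and far out in Y₂ we have w_c = 0. But w_c is constant, since ∂c = 0. So Y is one-ended, and ∂Y is connected.

Fix a base vertex y₀. We claim that every vertex p is uniformly close to a geodesic ray from y₀. Let c be the part of Σ in a very large ball about y₀. Project ∂c to Y and cone it to y₀ by geodesics. Since triangles are thin, ∂c bounds a finite chain c″ in a uniform neighbourhood of these geodesics. In particular c″ ⊂ Z_r for a fixed r.

Use the index for this r. The finite cycle c+c″ has index 0 at p, whereas w_c(p) = 1. So one of the geodesics passes uniformly close to p. Letting the ball grow gives the required ray.

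It follows that ∂Y has more than one point. Otherwise Y would be quasi-isometric to a ray, and so amenable.

### Step 7. The boundary is a quasicircle

Let γ be a geodesic line in Y, with endpoints ξ and η. By one-endedness, there are finite cycles agreeing with γ on arbitrarily large balls. Fill them in Z_{r₁} and pass to a subsequence converging simplex by simplex. This gives a chain c in Z_{r₁} with ∂c = γ.

The line γ bounds no chain in a bounded neighbourhood of itself. If it did, nearest-point projection to γ would make the locally finite fundamental class of ℝ a boundary. Apply Lemma 7 to c and to c+Σ. It follows that w_c takes both values at vertices arbitrarily far from γ.

Vertices close to a boundary point other than ξ and η are joined by geodesics far from γ. So w_c extends to a locally constant function on ∂Y∖{ξ,η}. A ray from y₀ that gets sufficiently far from γ stays far from it. By Step 6, the extension therefore takes both values.

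Thus every pair of points separates the nondegenerate metric continuum ∂Y. By Moore's characterization, ∂Y is a circle. The two level sets of w_c are the two arcs between ξ and η.

Give ∂Y a visual metric based at y₀. Suppose y₀ is far from γ. On one of the two arcs, w_c differs from w_c(y₀). Every ray from y₀ to that arc must pass uniformly close to γ. So the diameter of that arc is at most a constant times the distance between ξ and η. If y₀ is near γ, the same estimate is trivial. Hence ∂Y has bounded turning.

It is also doubling, because Y has bounded valence [BS, §9]. A doubling circle of bounded turning is quasisymmetric to the round circle [TV]. Visual hyperbolic geodesic spaces with quasisymmetric connected boundaries are quasi-isometric [BS, §§7–8]. So Y is quasi-isometric to ℍ². This completes the proof of Theorem B. ∎

## 6. Proof of Corollary C

Elements of G change distances in ℝ by less than 1, so f is coarsely Lipschitz. If m is an integer and u(0) > m, then f(guo) > f(go)+m for all g. A similar statement holds downwards. So the families U_r^± and {±f > n} are cofinal in each other.

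Consider the graph on Go that joins points within a large fixed distance. Choose m large, and u as above. Take an edge from go to g′o, and let t ∈ G·0 be the smaller value of f at its ends. By a translate of (E), the points guo and g′uo are joined by an edge path whose vertices satisfy f > t+1.

Choose these paths equivariantly. They define a map σ on 0-chains and 1-chains that commutes with ∂. Filling the resulting bounded loops in ℍ³ gives a bounded chain homotopy P from σ to the identity.

Let z be a locally finite 1-cycle in {f > n}. After a bounded homology, we may assume it lies in this graph. Then Pσᵏz lies in {f > n+k−c}, for a fixed c. So the sum of the Pσᵏz over k ≥ 0 is locally finite, lies in {f > n−c}, and has boundary z. The same argument works on the negative side.

Hence for each r there is R such that every locally finite 1-cycle outside Z_R bounds outside Z_r. Such a cycle has zero linking number with every finite cycle in Z_r. By Alexander duality, every finite 1-cycle in Z_r bounds in Z_{R+1}. This is (H).

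Theorem B now realizes the action. The projection O×ℝ → ℝ/ℤ is the required slithering. ∎
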